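\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ch}{\mathcal H}
\newcommand{\cd}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\bfM}{\mathbf M}
\newcommand{\bfH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\CAT}{CAT}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Optimal isoperimetric inequalities under an upper curvature bound]{Optimal isoperimetric inequalities in any dimension and codimension under an upper curvature bound}
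\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complete $\CAT(\kappa)$ space, $\kappa\in\R$, and $T$ an integral $m$-cycle in $X$, $m\geq2$. If $\kappa>0$, assume that $T$ has less mass than a great $m$-sphere. We show that $T$ can be filled with no more volume than that of the ball in the model space with boundary area $\bfM[T]$. Less volume suffices unless $T$ bounds an isometric copy of this ball. In Riemannian manifolds the same is true for flat chains mod $p$. For $\kappa\geq0$ the inequality persists when the multiplicity $\theta$ of $T$ is replaced by $\theta^{m/(m+1)}$. The proof rests on an optimal bound for the Willmore energy of an $m$-rectifiable measure in $X$ with mean curvature in $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

Among domains in $\R^{m+1}$ with a given boundary area, balls have the largest volume. If $\sigma_m$ denotes the area of the unit $m$-sphere, this reads
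$$|\Omega|\leq\gamma_m|\partial\Omega|^{\frac{m+1}{m}},\qquad \gamma_m=(m+1)^{-1}\sigma_m^{-1/m}.$$
In higher codimension the enclosed volume of a cycle $T$ is replaced by
$$\Fill[T]=\inf\{\bfM[S]\,:\,S\text{ an integral current},\ \partial S=T\},$$
where $\bfM$ is the mass and $\inf\emptyset=\infty$. Almgren \cite{Almgren} showed that the constant does not change.

\begin{theorem}[Almgren]
An integral $m$-cycle $T\neq0$ with compact support in $\R^n$ satisfies
\begin{equation}\label{eq:eucl}
\Fill[T]\leq\gamma_m\bfM[T]^{\frac{m+1}{m}},
\end{equation}
with equality exactly for round $m$-spheres.
\end{theorem}

The Cartan--Hadamard conjecture predicted that domains in a complete, simply connected manifold with sectional curvature at most $\kappa\leq0$ obey the isoperimetric inequality of the model space of curvature $\kappa$. It was proved in dimension two by Weil \cite{Weil} and Bol \cite{Bol}, and in dimension three by Kleiner \cite{Kleiner}. For $\kappa=0$, Croke \cite{Croke} settled dimension four and Chen--Ghomi--Wang \cite{CGW} all dimensions up to nine. The general case is due to OpenAI \cite{OAI1}, and the case of equality for $\kappa<0$ to Agnoletto--Da Silva--Nardulli--Resende \cite{ADNR}.

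In arbitrary codimension, \eqref{eq:eucl} was obtained with a non-optimal constant by Gromov \cite{Gromov} in Cartan--Hadamard manifolds and by Wenger \cite{Wenger} in $\CAT(0)$ spaces. For curves the optimal comparison is a consequence of Reshetnyak's theorem \cite{Resh}. Schulze \cite{Schulze} proved the optimal comparison, with rigidity, for $2$-dimensional integral cycles and cycles mod $2$ in Cartan--Hadamard manifolds, for every $\kappa\leq0$. Recently OpenAI \cite{OAI2} proved \eqref{eq:eucl} for all $m\geq2$ in proper $\CAT(0)$ spaces. Lytchak \cite{Lytchak} removed the properness assumption, characterised equality, and raised the following problem.

\smallskip
{\bf Question:} Do the optimal filling inequality and its rigidity extend to $\CAT(\kappa)$ spaces with $\kappa\neq0$?
\smallskip

We show that they do, for both signs of $\kappa$. A $\CAT(\kappa)$ space will always be complete and geodesic, but need not be locally compact. Currents are those of Ambrosio--Kirchheim \cite{AK}, and need not have compact support. Let $D=\pi/\sqrt\kappa$ if $\kappa>0$ and $D=\infty$ otherwise. For $R\leq D/2$ let $B_R$ be a closed ball of radius $R$ in the $(m+1)$-dimensional model space of curvature $\kappa$, with volume $v(R)$ and boundary area $a(R)$. Define the increasing function $V_\kappa$ by
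$$V_\kappa(a(R))=v(R).$$
Put $a_{\max}=a(D/2)=\sigma_m\kappa^{-m/2}$ if $\kappa>0$, and $a_{\max}=\infty$ otherwise.

\begin{theorem}\label{thm:main}
Let $X$ be a $\CAT(\kappa)$ space, $\kappa\in\R$, and let $T$ be an integral $m$-cycle in $X$ with $m\geq2$ and $\bfM[T]<a_{\max}$. Then there is an integral current $S$ with $\partial S=T$ and
\begin{equation}\label{eq:main}
\bfM[S]\leq V_\kappa(\bfM[T]).
\end{equation}
\end{theorem}

In particular \eqref{eq:main} holds for every area minimising $S$ with boundary $T$. For $\kappa>0$ nothing is assumed about the diameter of $\spt T$. The bound on the mass cannot be relaxed, since $X$ could be a great $m$-sphere. For $\kappa<0$, $m\geq3$ and codimension greater than one, we know of no earlier proof even in Cartan--Hadamard manifolds.

Equality is attained only by the model. Isometric embeddings are understood to preserve distances.

\begin{theorem}\label{thm:equality}
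Let $X$ be a $\CAT(\kappa)$ space and $T$ an integral $m$-cycle, $m\geq 2$, with $\bfM[T]=a(R)$, $0<R\leq D/2$.
\begin{itemize}
\item[$(i)$] If $R<D/2$, then $\Fill[T]=v(R)$ if and only if $T=\iota_\#\partial\cur{B_R}$ for an isometric embedding $\iota:B_R\to X$.
\item[$(ii)$] If $\kappa>0$ and $R=D/2$, then $\Fill[T]<v(R)$, or $T=\iota_\#\partial\cur{B_R}$ for an isometric embedding $\iota$ of the great sphere $\partial B_R$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:modp}
Let $X$ be a compact Riemannian manifold, possibly with boundary, which is a $\CAT(\kappa)$ space. Then Theorems \ref{thm:main} and \ref{thm:equality} hold for flat chains mod $p$ in $X$, for every $p\geq2$.
\end{theorem}

Closed balls in a Cartan--Hadamard manifold are convex, so this covers all compactly supported cycles mod $p$ in such a manifold. Thus the filling inequality of \cite{Schulze} and its equality case hold in every dimension $m\geq2$. (The curvature bound is written $-\kappa$ there.)

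The method also improves \eqref{eq:eucl} itself.

\begin{theorem}\label{thm:weights}
Let $X$ be a $\CAT(\kappa)$ space with $\kappa\geq0$. Let $T$ be an integral $m$-cycle, $m\geq2$, carried by the rectifiable set $\Sigma$ with multiplicity $\theta\geq1$. If $\bfM_*[T]:=\int_\Sigma\theta^{\frac m{m+1}}d\ch^m<a_{\max}$, then
$$\Fill[T]\leq V_\kappa(\bfM_*[T]).$$
\end{theorem}

For $\kappa=0$ this is an equality for every multiple of a round sphere, so the exponent is optimal. By H\"older's inequality it implies the bound $\Fill[T]\leq\gamma_m\ch^m(\Sigma)^{1/m}\,\bfM[T]$ in terms of size and mass, which in $\R^n$ is due to Almgren \cite{Almgren}. For $\kappa<0$ the function $V_\kappa$ grows linearly, and high multiples of a sphere show that the statement fails.

All of these results are derived from a lower bound on the Willmore energy. We state it here for manifolds. The version for $\CAT(\kappa)$ spaces is Theorem \ref{thm:general}.

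\begin{theorem}\label{thm:willmore}
Let $M$ be a Riemannian manifold without boundary which is a $\CAT(\kappa)$ space. Let $\mu\neq0$ be the weight of an integral $m$-varifold in $M$, $m\geq2$, with compact support and with first variation given by a mean curvature vector $\bfH\in L^2(\mu)$. Then
\begin{equation}\label{eq:willmore}
\int\Big(\frac{|\bfH|^2}{m^2}+\kappa\Big)d\mu\geq\sigma_m^{2/m}\mu(M)^{\frac{m-2}m}.
\end{equation}
If equality holds, the varifold has multiplicity one, and it is the boundary of an isometrically embedded ball $B_R$, $R<D/2$, or an isometrically embedded great sphere.
\end{theorem}

For $m=2$ and $\kappa\leq0$ this is \cite[Theorem 1.4]{Schulze}. For $m\geq3$ we deduce it from an optimal Sobolev inequality, Theorem \ref{thm:sobolev}. Smooth versions of that inequality were proved by OpenAI \cite[Theorem 3.1]{OAI1} in Cartan--Hadamard manifolds and by Case--Mengesha \cite{CM} in space forms; see also \cite{ADNR,ChenMa}.

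\begin{remark}
Our results concern minimising fillings. We do not prove \eqref{eq:main} for submanifolds $S$ which are merely minimal. To our knowledge this is open in high codimension even in $\R^n$; see Brendle \cite{Brendle} for codimension at most two.
\end{remark}

We now describe the proof. If \eqref{eq:main} fails, Ekeland's principle produces a cycle whose mean curvature is strictly smaller than that of the model sphere of the same area. This contradicts \eqref{eq:willmore}. The reduction to a mean curvature bound is Almgren's idea, and we use it in the form given in \cite{Lytchak}. To prove the Sobolev inequality we suppose that its best constant is too small and take a minimiser. Deforming the minimiser towards a function concentrated at a point gives an upper bound for a weighted second moment about that point. A barycentre gives a lower bound, and the two are incompatible. This scheme is due to OpenAI \cite{OAI2}, for $\kappa=0$ and a constant bound on the mean curvature; see the account in \cite{Lytchak}.

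Three things are added here. First, we separate the scheme into a Harnack inequality for supersolutions, in which curvature plays no role, and a family of supersolutions and barycentres which is available for every $\kappa$. Second, we obtain the minimiser from a pointwise bound on the Green operator and the sharp Hardy--Littlewood--Sobolev inequality. This replaces the induction on the dimension used in \cite{Lytchak}, and allows unbounded mean curvature and arbitrary densities. Third, in the case of equality we construct the isometry onto a sphere directly from the gradients of distance functions at one point.

{\bf Structure of the paper.} In \S\ref{sec:radial} we define mean curvature bounds in a $\CAT(\kappa)$ space and derive them for almost minimising cycles. In \S\ref{sec:var} we prove Theorems \ref{thm:main}--\ref{thm:weights}, assuming the bound on the Willmore energy. The Sobolev inequality is proved in \S\ref{sec:sobolev}, and the bound on the Willmore energy, with its equality case, in \S\ref{sec:willmore}. The appendix contains three auxiliary lemmas.

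\section{Radial deformations}\label{sec:radial}

From now on $m\geq2$ and $X$ is a $\CAT(\kappa)$ space; see \cite{BH} for the basic comparison results. Let $\sn$ solve $\sn''+\kappa\sn=0$ with $\sn(0)=0$, $\sn'(0)=1$, and put
$$\cs=\sn',\qquad \md(r)=\int_0^{\min\{r,D\}}\sn(s)\,ds .$$
On $[0,D]$ we have $\cs=1-\kappa\md$ and $\sn^2=2\md-\kappa\md^2$. Moreover $a(R)=\sigma_m\sn^mR$ and $v'=a$. If two sides of a model triangle have lengths $r,r'$ and enclose the angle $\vartheta$, the length $l$ of the third side satisfies
\begin{equation}\label{eq:cos}
\begin{split}
\md l&=\md|r-r'|+\sn r\sn r'\,(1-\cos\vartheta)\\
&=\md r+\md r'-\kappa\md r\md r'-\sn r\sn r'\cos\vartheta .
\end{split}
\end{equation}
For $x,y\in X$ we write $r_y(x)=d(x,y)$ and $P_y(x)=P(x,y)=\md d(x,y)$.

A Lipschitz map from a subset of Euclidean space to $X$ has a metric differential almost everywhere \cite{Kirchheim}. This seminorm is Euclidean. Indeed, by the four point condition \cite[II.1.11]{BH} it satisfies $\|e+e'\|^2+\|e-e'\|^2\leq2\|e\|^2+2\|e'\|^2$, and hence the parallelogram law. So by \cite{Kirchheim}, for every $\delta>0$ a countably $\ch^m$-rectifiable set $\Sigma\subset X$ is, up to a null set, a countable disjoint union of compact sets which are $(1+\delta)$-bi-Lipschitz to subsets of $\R^m$. We call these sets \emph{$\delta$-charts}. Almost every $x\in\Sigma$ has a Euclidean tangent space $T_x\Sigma$, and Lipschitz functions have gradients $\nabla f\in T_x\Sigma$ almost everywhere. The mass measure of an integral current carried by $\Sigma$ with multiplicity $\theta$ is $\theta\ch^m\res\Sigma$, see \cite[Theorem 9.5]{AK}.

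By a \emph{rectifiable measure} we mean a finite measure $\mu=\Theta\,\ch^m\res\Sigma\neq0$, with $\Sigma$ as above and real density $\Theta\geq1$. We set
$$n_y=\big(2P_y-\kappa P_y^2-|\nabla P_y|^2\big)^{1/2}.$$
Where $r_y<D$ this equals $\sn r_y\,(1-|\nabla r_y|^2)^{1/2}$. In a manifold it is the length of the normal part of the ambient gradient of $P_y$.

\begin{definition}\label{def:mc}
Let $0\leq h\in L^2(\mu)$. A rectifiable measure $\mu$ has \emph{mean curvature at most $mh$} if
\begin{equation}\label{eq:mc}
\cd_y(f):=\int\Big(mf\,(hn_y-1+\kappa P_y)-\langle\nabla f,\nabla P_y\rangle\Big)d\mu\geq0
\end{equation}
for all $y\in X$ and all Lipschitz functions $f\geq0$ with bounded support.
\end{definition}

For $\kappa=0$ and constant $h$ this is the radial inequality of \cite{OAI2,Lytchak}.

\begin{lemma}\label{lem:cutoff}
If $\kappa>0$, it suffices to check \eqref{eq:mc} when $\sup_{\spt f}r_y<D$.
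\end{lemma}
\begin{proof}
Multiply a general $f$ by $\chi(r_y)$, where $\chi$ decreases linearly from $1$ to $0$ on $[D-2\delta,D-\delta]$. On this interval $|\chi'|\sn\leq2$, so the term containing $\chi'$ is at most $2\sup f\cdot\mu(\{D-2\delta\leq r_y<D\})$, which tends to zero with $\delta$. Hence the integral in \eqref{eq:mc}, taken over $\{r_y<D\}$, is non-negative. On $\{r_y\geq D\}$ the integrand is almost everywhere $mf\geq0$.
\end{proof}

To treat Theorems \ref{thm:main} and \ref{thm:weights} together, we fix $\omega\in(0,1]$ and put
$$\varphi(\theta)=\max\{\theta^{\frac m{m+1}},\omega\theta\},\qquad \bfM_\varphi[T]=\int_\Sigma\varphi(\theta)\,d\ch^m .$$
The function $\varphi$ is increasing and subadditive, and $\omega\bfM\leq\bfM_\varphi\leq\bfM$. In particular $\bfM_\varphi=\bfM$ for $\omega=1$.

\begin{proposition}\label{prop:firstvar}
Let $T\neq0$ be an integral $m$-cycle and $\Lambda\geq0$. Assume that, for integral $(m+1)$-currents $S$ with $\bfM[S]\to0$,
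\begin{equation}\label{eq:almostmin}
\bfM_\varphi[T+\partial S]\geq\bfM_\varphi[T]-m\Lambda\bfM[S]-o(\bfM[S]).
\end{equation}
Then $\mu=\varphi(\theta)\ch^m\res\Sigma$ has compact support and mean curvature at most $mh$, where $h=\Lambda\theta/\varphi(\theta)$.
\end{proposition}
\begin{proof}
Let $r=r_y$, and let $f\geq0$ be Lipschitz with $\sup_{\spt f}r<D$. For small $t\geq0$ put $s=r-tf\sn r$. If $f(x)>0$, let $\Psi(t,x)$ be the point at distance $s$ from $y$ on the geodesic from $y$ to $x$. Otherwise let $\Psi(t,x)=x$. Uniformly on $\{0<r<D\}$,
$$\ell:=\frac{\sn s}{\sn r}=1-tf\cs r+O(t^2).$$
For nearby points $x,x'$ in this set, triangle comparison and \eqref{eq:cos} give
$$\md d\big(\Psi(t,x),\Psi(t',x')\big)\leq\md|s-s'|+\ell\ell'\big(\md d(x,x')-\md|r-r'|\big),$$
where primes denote values at $(t',x')$. Thus $\Psi$ is locally Lipschitz with a uniform constant, and hence Lipschitz. If $g$ denotes the inner product of $T_x\Sigma$, the square of the metric differential of $\Psi$ on $\R\oplus T_x\Sigma$ is bounded by the quadratic form
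$$ds^2+\ell^2(g-dr^2).$$
Since $\partial_ts=-f\sn r$, this form has determinant $(\ell^mfn_y)^2$. Its restriction to $T_x\Sigma$ is $g-2t\,(f\cs r\;g+df\,dP_y)+O(t^2)$.

Let $S_t=\Psi_\#(\cur{0,t}\times T)$. Only a bounded part of $T$ is moved, and the homotopy formula \cite{AK,Wenger} gives $T+\partial S_t=\Psi(t,\cdot)_\#T$. By the area formula and the subadditivity of $\varphi$,
\begin{align*}
\bfM_\varphi[T+\partial S_t]&\leq\bfM_\varphi[T]-t\int\big(mf\cs r+\langle\nabla f,\nabla P_y\rangle\big)d\mu+O(t^2),\\
\bfM[S_t]&\leq t\int_\Sigma fn_y\,\theta\,d\ch^m+O(t^2).
\end{align*}
Inserting this into \eqref{eq:almostmin} and using Lemma \ref{lem:cutoff} proves \eqref{eq:mc}.

Now let $f$ approximate the characteristic function of $\{r<s\}$, and write $b(s)=\mu(\{r<s\})$. As $h\leq\Lambda/\omega$, we obtain $b'(s)\geq(m/s-C)\,b(s)$ for almost every $s<s_0$, with $C$ and $s_0$ independent of $y$. So $e^{Cs}s^{-m}b(s)$ is non-decreasing. For $\mu$-almost every $y$ its limit at $0$ is at least the volume of the unit $m$-ball, by the Lebesgue density theorem in $\delta$-charts. Hence $b(s)\geq cs^m$ for $s<s_0$ and all $y$ in a dense subset of $\spt\mu$. Since $\mu$ is finite, $\spt\mu$ is totally bounded, and therefore compact.
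\end{proof}

The following estimate will be proved in \S\ref{sec:willmore}.

\begin{theorem}\label{thm:general}
Let $\mu=\Theta\,\ch^m\res\Sigma$ be a rectifiable measure in $X$ with compact support $K$ and mean curvature at most $mh$. Then
\begin{equation}\label{eq:general}
\int(h^2+\kappa)\,d\mu\ \geq\ \sigma_m^{2/m}\,\|\Theta\|_{L^{m/(m-2)}(\ch^m\res\Sigma)}\ \geq\ \sigma_m^{2/m}\mu(X)^{\frac{m-2}m},
\end{equation}
where the norm is the $L^\infty$-norm if $m=2$. If the two outer terms are equal, then $\mu=\ch^m\res K$, and $K=\iota(\partial B_R)$ for an isometric embedding $\iota$ of $\partial B_R$, $R\leq D/2$, with the metric of the model space. If $R<D/2$, then $\iota$ extends to an isometric embedding of $B_R$.
\end{theorem}

By H\"older's inequality, \eqref{eq:general} implies
\begin{equation}\label{eq:chen}
\int_\Sigma(h^2+\kappa)_+^{m/2}\,d\ch^m\geq\sigma_m .
\end{equation}

\section{The variational argument}\label{sec:var}

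We will use that $V_\kappa^{-1}$ has the derivative
\begin{equation}\label{eq:profile}
(V_\kappa^{-1})'(v(R))=\frac{a'(R)}{a(R)}=m\,\frac{\cs R}{\sn R},\qquad 0<R\leq D/2,
\end{equation}
which is one-sided at $R=D/2$, and that $\cs^2+\kappa\sn^2=1$.

\begin{proposition}\label{prop:fill}
Assume that $\omega=1$ or $\kappa\geq0$. Then every integral $m$-cycle $T$ with $\bfM_\varphi[T]<a_{\max}$ satisfies $\Fill[T]\leq V_\kappa(\bfM_\varphi[T])$.
\end{proposition}
\begin{proof}
Let $\mathcal Z$ be the set of integral cycles $T'$ with $\Fill[T'-T]<\infty$ and $\bfM_\varphi[T']\leq\bfM_\varphi[T]$, with the metric $\Fill[T'-T'']$. By Lemma \ref{lem:lsc}, $\bfM_\varphi$ is lower semicontinuous in this metric.

The space $\mathcal Z$ is complete. Indeed, a Cauchy sequence has a subsequence with $T_{j+1}-T_j=\partial S_j$ and $\sum\bfM[S_j]<\infty$. The sum $S=\sum S_j$ is integer rectifiable. Its boundary has finite mass, because the masses $\bfM[T_j]$ are bounded. So $S$ is integral by \cite[Theorem 8.6]{AK}, and $T_j\to T_1+\partial S\in\mathcal Z$.

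Fix $c\in(0,1)$. Ekeland's principle \cite{Ekeland}, applied to $V_\kappa\circ\bfM_\varphi$, gives $T'\in\mathcal Z$ with
\begin{align}
V_\kappa(\bfM_\varphi[T'])+c\Fill[T-T']&\leq V_\kappa(\bfM_\varphi[T]),\label{eq:ek1}\\
V_\kappa(\bfM_\varphi[T'])-c\Fill[T''-T']&\leq V_\kappa(\bfM_\varphi[T''])\quad\text{for all }T''\in\mathcal Z.\label{eq:ek2}
\end{align}
Suppose that $T'\neq0$, and write $\bfM_\varphi[T']=a(R)$ with $0<R<D/2$. Every cycle $T'+\partial S$ with smaller $\bfM_\varphi$ than $T'$ lies in $\mathcal Z$. So by \eqref{eq:ek2} and \eqref{eq:profile}, $T'$ satisfies \eqref{eq:almostmin} with $\Lambda=c\cs R/\sn R$. Let $\mu$ and $h$ be given by Proposition \ref{prop:firstvar}, so that $\Theta=\varphi(\theta)\geq1$. If $\omega=1$, then $h=\Lambda$. In general $h\leq\Lambda\Theta^{1/m}$. Under either of our assumptions it follows that
$$(h^2+\kappa)_+\leq(\Lambda^2+\kappa)_+\,\Theta^{2/m}.$$
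Since $(\Lambda^2+\kappa)_+<\sn^{-2}R$, we get from \eqref{eq:chen} the contradiction
$$\sigma_m\leq(\Lambda^2+\kappa)_+^{m/2}\,a(R)<\sigma_m .$$
Thus $T'=0$, and \eqref{eq:ek1} gives the claim as $c\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weights}]
Let $\omega\to0$ in Proposition \ref{prop:fill}. Then $\bfM_\varphi[T]\to\bfM_*[T]$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:equality} and \ref{thm:modp}]
We take $\omega=1$. Proposition \ref{prop:fill} shows that $\Fill[T]\leq V_\kappa(\bfM[T])$ whenever $\bfM[T]<a_{\max}$. If the inequality is strict, or if $T=0$, a filling as in \eqref{eq:main} exists. Otherwise it is provided by Theorem \ref{thm:equality}$(i)$.

\smallskip
{\bf The equality case:} Let $\bfM[T]=a(R)$ with $0<R\leq D/2$, and assume that $v(R)\leq\Fill[T]\leq\infty$. If $\bfM[T+\partial S]<a(R)$, then
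$$v(R)\leq\Fill[T]\leq\bfM[S]+V_\kappa(\bfM[T+\partial S]).$$
So $T$ satisfies \eqref{eq:almostmin} with $\Lambda=\cs R/\sn R$, and Proposition \ref{prop:firstvar} applies to the mass measure $\mu$ of $T$ with $h=\Lambda$. Since
$$\int(h^2+\kappa)\,d\mu=\frac{a(R)}{\sn^2R}=\sigma_m^{2/m}a(R)^{\frac{m-2}m},$$
we are in the equality case of Theorem \ref{thm:general}. Hence $T$ has multiplicity one on an isometric copy of a model sphere, whose radius must be $R$. By the constancy theorem $T=\pm\iota_\#\partial\cur{B_R}$, and the sign can be changed by a reflection. This proves $(ii)$ and one direction of $(i)$.

Conversely, let $\iota:B_R\to X$ be an isometric embedding with $R<D/2$. Its image is closed and convex, and there is a $1$-Lipschitz retraction $\pi$ of $X$ onto it. For $\kappa\leq0$ this is the nearest point projection. For $\kappa>0$ we use the theorem of Lytchak--Petrunin \cite{LP}: a closed convex set which lies within distance $D/2$ of one of its points is a $1$-Lipschitz retract. If $\partial S=\iota_\#\partial\cur{B_R}$, then $(\iota^{-1}\circ\pi)_\#S=\cur{B_R}$ by the constancy theorem. So $\bfM[S]\geq v(R)$.

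\smallskip
{\bf Flat chains mod $p$:} Embed the Riemannian manifold $X$ in some $\R^n$ by Nash's theorem, and use the theory of \cite[4.2.26]{Federer}; see also \cite{White}. A flat chain mod $p$ of finite mass is rectifiable, with an integer multiplicity $1\leq\theta\leq p/2$, and mass is lower semicontinuous under flat convergence. These two facts give the completeness of $\mathcal Z$ and replace Lemma \ref{lem:lsc}. The area and homotopy formulas and the constancy theorem hold mod $p$. No other property of the coefficients was used.
\end{proof}

\section{An optimal Sobolev inequality}\label{sec:sobolev}

In this section and the next, $\mu$, $K$ and $h$ are as in Theorem \ref{thm:general}. Test functions are Lipschitz functions on $K$. We put $k=(m-2)/2$. For $m\geq3$ we also put $q=2m/(m-2)=2+2/k$ and
$$Q(f,g)=\int\Big(\frac{\langle\nabla f,\nabla g\rangle}{k(k+1)}+(h^2+\kappa)fg\Big)d\mu,\qquad Q(f)=Q(f,f).$$

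\begin{theorem}\label{thm:sobolev}
If $m\geq3$, every Lipschitz function $f$ on $K$ satisfies
$$Q(f)\geq\sigma_m^{2/m}\Big(\int|f|^q\,\Theta^{1/k}\,d\mu\Big)^{2/q}.$$
\end{theorem}

We begin with a family of supersolutions. For $y\in X$, $A>0$ and $b\geq0$ let
\begin{equation}\label{eq:tau}
\tau=A+bP_y,\qquad N=\kappa A^2+2Ab .
\end{equation}
In the model space, the conformal factor $\tau^{-2}$ gives a metric of constant curvature $N$. By \eqref{eq:mc}, the quantity
$$\cR(f)=\int f\tau^{-k-2}(h\tau-bn_y)^2\,d\mu+\frac b{k+1}\,\cd_y(f\tau^{-k-1})$$
is non-negative for $f\geq0$.

\begin{lemma}\label{lem:bubble}
If $m\geq3$, then
\begin{equation}\label{eq:bubble}
Q(\tau^{-k},f)=N\int f\tau^{-k-2}\,d\mu+\cR(f).
\end{equation}
If $m=2$, the same holds for $f=1$, with left-hand side $\int(h^2+\kappa)\,d\mu$.
\end{lemma}
\begin{proof}
We omit the index $y$. As $m=2(k+1)$, the term $\frac b{k+1}\cd(f\tau^{-k-1})$ is the integral of
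$$f\tau^{-k-2}\big(2b\tau(hn-1+\kappa P)+b^2|\nabla P|^2\big)-\frac b{k+1}\tau^{-k-1}\langle\nabla f,\nabla P\rangle .$$
The last term, with its sign, is the gradient term of $Q(\tau^{-k},f)$, and it vanishes for $f=1$. We have $|\nabla P|^2=2P-\kappa P^2-n^2$ and
$$\kappa\tau^2+2b\tau(1-\kappa P)-b^2(2P-\kappa P^2)=N .$$
So the bracket equals $(h^2+\kappa)\tau^2-N-(h\tau-bn)^2$.
\end{proof}

The choice $A=\eps$, $b=1$ will be denoted by $\tau_\eps$, $N_\eps$, $\cR_\eps$. Note that $N_\eps>0$ for small $\eps$. We need the constants
$$C_m=\int_{\R^m}2\Big(1+\frac{|\zeta|^2}2\Big)^{-k-2}d\zeta=\frac{2^{k+1}\sigma_{m-1}}{k+1},\qquad \beta=\frac{\Gamma(k+1)\Gamma(k+2)}{\Gamma(2k+2)} .$$
They satisfy $C_2=4\pi$ and
\begin{equation}\label{eq:const}
2^k\beta\,C_m=\sigma_{m-1}\int_0^\pi\sin^{m-1}s\,ds=\sigma_m .
\end{equation}

\begin{lemma}\label{lem:conc}
Let $m\geq2$ and $0\leq g\in L^1(\mu)$. For $\mu$-almost every $y$,
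$$\liminf_{\eps\to0}N_\eps\int g\,\tau_\eps^{-k-2}\,d\mu\geq C_m\Theta(y)g(y).$$
\end{lemma}
\begin{proof}
Restrict the integral to a $\delta$-chart, in which $y$ corresponds to a Lebesgue point $\zeta_0$ of the function $g\Theta$, extended by zero. Substitute $\zeta_0+\sqrt\eps\,\zeta$ with $|\zeta|\leq L$. Since $\md r=r^2/2+O(r^4)$ and $N_\eps/\eps\to2$, letting $\eps\to0$ and then $L\to\infty$ gives the claim up to a factor $(1+\delta)^{-C(m)}$. Finally let $\delta\to0$ along a sequence.
\end{proof}

For the rest of this section $m\geq3$. Take $w=\tau_\eps^{-k}$ with $N_\eps>0$. Then
$$Q(f)=Q(w,f^2/w)+\frac1{k(k+1)}\int w^2|\nabla(f/w)|^2d\mu\geq c\int f^2d\mu$$
by \eqref{eq:bubble}. So $Q$ is an inner product, and $Q(f)$ is comparable to $\int(|\nabla f|^2+(1+h^2)f^2)\,d\mu$. Let $\mathsf H$ be the completion of the Lipschitz functions with respect to $Q$. The inclusion extends to a bounded map $\mathsf H\to L^2(\mu)$, $U\mapsto\bar U$, which we do not need to be injective. We write $U\geq0$ if $U$ is a limit in $\mathsf H$ of non-negative Lipschitz functions. In that case
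\begin{equation}\label{eq:super}
Q(\tau^{-k},U)\geq N\int\bar U\tau^{-k-2}\,d\mu .
\end{equation}

Let $\lambda\neq0$ be a measure with $\lambda\leq C\mu$, and put
$$Y=\inf_f\,Q(f)/\|f\|^2_{L^q(\lambda)} .$$
By a \emph{minimiser} we mean $U\in\mathsf H$ with $U\geq0$, $\|\bar U\|_{L^q(\lambda)}=1$ and $Q(U)=Y>0$. Writing $u=\bar U$, a minimiser satisfies
\begin{equation}\label{eq:EL}
Q(U,\psi)=Y\int u^{q-1}\bar\psi\,d\lambda\qquad\text{for all }\psi\in\mathsf H .
\end{equation}
We associate to it the probability measure $\nu=u^q\lambda$ and the function $\rho=u^{1/k}$.

The next lemma is a sharp weak Harnack inequality. It is a form of the monotonicity argument of \cite{OAI2,Lytchak} which uses only that $\tau^{-k}$ is a supersolution. A related use of a Sobolev inequality appears in Bakry--Ledoux \cite{BL}.

\begin{lemma}\label{lem:harnack}
Let $U$ be a minimiser, and let $\tau$ be as in \eqref{eq:tau} with $N\geq0$. Then
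$$2^k\beta\Big(\int\rho\tau\,d\nu\Big)^k\int(\rho\tau)^{-k}\,d\nu\leq1 .$$
In particular $\int\rho\,d\nu<\infty$.
\end{lemma}
\begin{proof}
For real variables $u\geq0$ and $w>0$ let $z=u^{1/k}/(u^{1/k}+w^{1/k})$, and put
\begin{gather*}
\Phi=u(1-z)^k=wz^k,\\
F=kw\int_0^zs^{k-1}(1-s)^{k+1}ds,\qquad G=ku\int_0^zs^{k+1}(1-s)^{k-1}ds .
\end{gather*}
These functions are homogeneous of degree one. Differentiating $u=w(z/(1-z))^k$ gives
$$\Phi_u=(1-z)^{k+1},\qquad\Phi_w=z^{k+1},\qquad F_u=\Phi_u^2,\qquad G_w=-\Phi_w^2 .$$
By Euler's relation, $F_w$ and $G_u$ are bounded as well. Moreover
$$uF-wG=kuw\int_0^zs^{k-1}(1-s)^{k-1}(1-2s)\,ds=\Phi^2,$$
and Euler's relation turns this into $F_w-G_u=2\Phi_u\Phi_w$. Now take $w=(t\tau)^{-k}$ with $t>0$, and a Lipschitz function $f\geq0$. The identities above and \eqref{eq:bubble} give
$$Q(\Phi(f,w))=Q(f,F(f,w))-Q(w,G(f,w))\leq Q(f,F(f,w)).$$
Apply this to $f_j\geq0$ with $f_j\to U$ in $\mathsf H$, so that $f_j\to u$ in $L^q(\lambda)$. Since $0\leq F(f_j,w)\leq f_j$ and $F$ is Lipschitz, the sequence $F(f_j,w)$ is bounded in $\mathsf H$. From the definition of $Y$ and \eqref{eq:EL} we obtain
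\begin{equation}\label{eq:test}
\|\Phi(u,w)\|^2_{L^q(\lambda)}\leq\int u^{q-1}F(u,w)\,d\lambda .
\end{equation}

Put $\xi=\rho\tau$ and $Z_0(t)=\int(1+t\xi)^{-m}d\nu$. As $1-z=(1+t\xi)^{-1}$ and $kq=m$, the left-hand side of \eqref{eq:test} is $Z_0^{k/(k+1)}$. As $F$ is the primitive of $\Phi_u^2$ in $u$, the right-hand side is
$$Z(t):=\int_0^1Z_0(ts^{1/k})\,ds=kt^{-k}\int_0^ts^{k-1}Z_0(s)\,ds .$$
Hence $Z+tZ'/k=Z_0\leq Z^{1+1/k}$. This says that $(Z^{-1/k}-1)/t$ is non-decreasing. By monotone convergence,
$$\lim_{t\to0}\frac{1-Z(t)}t=2k\int\xi\,d\nu,\qquad\lim_{t\to\infty}t^kZ(t)=\beta\int\xi^{-k}d\nu ,$$
where we used $k\int_0^\infty s^{k-1}(1+s)^{-m}ds=\beta$. The integral $\int\xi^{-k}d\nu=\int u^{q-1}\tau^{-k}d\lambda$ is positive and finite. Comparing the limits at $0$ and at $\infty$ gives $2\int\xi\,d\nu\leq(\beta\int\xi^{-k}d\nu)^{-1/k}$.
\end{proof}

To obtain a minimiser we restrict the $L^q$-norm to a good set. Fix $\delta>0$, and let $E=E_1\cup\dots\cup E_l\subset\Sigma$ be a finite disjoint union of $\delta$-charts of positive measure such that
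$$\Theta(x)\leq(1+\delta)\Theta(y),\qquad d(x,y)^2\leq2(1+\delta)P(x,y)\qquad\text{for }x,y\in E_i .$$
For fixed $\delta$, such sets $E$ exhaust $\Sigma$ up to a null set. We take $\lambda=\Theta^{1/k}\mu\res E$, and write $\|\cdot\|_p$ for the norm of $L^p(\lambda)$.

\begin{lemma}\label{lem:exist}
There is a constant $C(m)\geq0$ such that a minimiser exists whenever $Y<Y_\delta:=(1+\delta)^{-C(m)}\sigma_m^{2/m}$.
\end{lemma}
\begin{proof}
Let $J:\mathsf H\to L^2(\lambda)$ be the map $U\mapsto\bar U|_E$, and let $0\leq g\in L^2(\lambda)$. The element $J^*g$ minimises the functional
$$Q(\psi)-2\int g\,J\psi\,d\lambda=Q(\psi-J^*g)-Q(J^*g).$$
Replacing a Lipschitz function by its absolute value does not increase this functional, so $J^*g\geq0$. We apply \eqref{eq:super} to $J^*g$ and $\tau_\eps$, and note that $Q(\tau_\eps^{-k},J^*g)=\int g\tau_\eps^{-k}d\lambda$. By Lemma \ref{lem:conc}, for almost every $y\in E$,
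\begin{equation}\label{eq:green}
0\leq JJ^*g(y)\leq Ig(y):=\frac1{C_m\Theta(y)}\int g\,P_y^{-k}\,d\lambda .
\end{equation}
The kernel of $I$ is $O(d^{2-m})$ in each chart and bounded between different charts, so $I$ is compact on $L^2(\lambda)$. A positive operator on $L^2$ which is dominated by a compact one is compact \cite{DF}. Hence $JJ^*$, and with it $J$, is compact.

On $\R^m$ the kernel $C_m^{-1}(|x-y|^2/2)^{-k}$ is the Green function of $-\Delta/(k(k+1))$. By the sharp Hardy--Littlewood--Sobolev inequality \cite{Lieb}, its norm from $L^{q'}$ to $L^q$ is $\sigma_m^{-2/m}$, where $q'=2m/(m+2)$. We transfer this to $E_i$. If $\Theta$ is constant there, then $\int gIg\,d\lambda$ and $\|g\|_{q'}^2$ contain the same factor $\Theta^{1+2/k}$. So for a suitable $C(m)$ we have $\int gIg\,d\lambda\leq Y_\delta^{-1}\|g\|_{q'}^2$ for $g\geq0$ supported in $E_i$. Since $q'<2$, we have $\sum_i\|g1_{E_i}\|_{q'}^2\leq\|g\|_{q'}^2$. Together with \eqref{eq:green} this gives, for all $g\in L^2(\lambda)$ and $\psi\in\mathsf H$,
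\begin{equation}\label{eq:dual}
\Big(\int g\,J\psi\,d\lambda\Big)^2\leq Q(\psi)\int|g|\,I|g|\,d\lambda\leq Q(\psi)\big(Y_\delta^{-1}\|g\|_{q'}^2+C_E\|g\|_1^2\big).
\end{equation}
Thus $J$ is bounded into $L^q(\lambda)$, so $Y>0$, and \eqref{eq:dual} extends to $g\in L^{q'}(\lambda)$.

Suppose that $\psi_j\to0$ weakly in $\mathsf H$, and that $Q(\psi_j)$ and $\|J\psi_j\|_q$ converge. We claim that
\begin{equation}\label{eq:aubin}
\lim Q(\psi_j)\geq Y_\delta\lim\|J\psi_j\|_q^2 .
\end{equation}
We may assume that the right-hand side is positive. By compactness and interpolation, $\|J\psi_j\|_{q-1}\to0$. So the functions $g_j=|J\psi_j|^{q-2}J\psi_j/\|J\psi_j\|_q^{q-1}$ satisfy $\|g_j\|_{q'}=1$ and $\|g_j\|_1\to0$, and \eqref{eq:dual} gives the claim.

We conclude as in the Yamabe problem. Take Lipschitz functions $f_j\geq0$ with $\|f_j\|_q=1$ and $Q(f_j)\to Y$. Along a subsequence, $f_j\to U$ weakly in $\mathsf H$ and $f_j\to JU$ almost everywhere on $E$. Put $t=\|JU\|_q^q$. The Brezis--Lieb lemma \cite{BrL} gives $\|f_j-JU\|_q^q\to1-t$, and by \eqref{eq:aubin}
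$$Y=Q(U)+\lim Q(f_j-U)\geq Yt^{2/q}+Y_\delta(1-t)^{2/q}\geq Yt+Y_\delta(1-t).$$
As $Y<Y_\delta$, we get $t=1$. Then $Q(U)=Y$ and $f_j\to U$ strongly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sobolev}]
It suffices to show that $Y\geq Y_\delta$, since we can then exhaust $\Sigma$ by the sets $E$ and let $\delta\to0$. Suppose not, and let $U$ be a minimiser. By \eqref{eq:EL} and \eqref{eq:super}, every $\tau$ as in \eqref{eq:tau} satisfies
\begin{equation}\label{eq:pair}
Y\int(\rho\tau)^{-k}d\nu=Q(U,\tau^{-k})\geq N\int u\,\tau^{-k-2}\,d\mu .
\end{equation}
We insert this, for $\tau=\tau_\eps$, into Lemma \ref{lem:harnack} and let $\eps\to0$. Lemma \ref{lem:conc} and \eqref{eq:const} give, for almost every $y\in E$,
\begin{equation}\label{eq:moment}
\Theta(y)^{1/k}\rho(y)\int\rho P_y\,d\nu\leq\eta:=(Y/\sigma_m)^{1/k}.
\end{equation}

Let $L=\int\rho\,d\nu$. Let $\tau$ be the function which Lemma \ref{lem:bary} associates to the probability measure $\rho\nu/L$, and put $\xi=\rho\tau$. Then $\int\xi\,d\nu=LN$, so $N>0$, and \eqref{eq:moment} gives $\Theta^{1/k}L\xi\leq\eta$ almost everywhere on $E$. Recalling that $\nu=\rho^{2k+2}\Theta^{1/k}\mu\res E$, we deduce from \eqref{eq:pair} that
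\begin{equation*}
\begin{split}
Y\int\xi^{-k}d\nu&\geq N\int\Theta^{-1/k}\xi^{-k-2}d\nu\geq\frac{LN}\eta\int\xi^{-k-1}d\nu\\
&=\frac1\eta\int\xi\,d\nu\int\xi^{-k-1}d\nu\geq\frac1\eta\int\xi^{-k}d\nu .
\end{split}
\end{equation*}
The last step is Chebyshev's inequality for oppositely ordered functions. Hence $Y\eta\geq1$, that is, $Y\geq\sigma_m^{1/(k+1)}=\sigma_m^{2/m}\geq Y_\delta$. This is a contradiction.
\end{proof}

\section{An optimal lower bound on the Willmore energy}\label{sec:willmore}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For $m\geq3$, the first inequality in \eqref{eq:general} is Theorem \ref{thm:sobolev} with $f=1$. For $m=2$, Lemmas \ref{lem:bubble} and \ref{lem:conc} give, for $\mu$-almost every $y$,
\begin{equation}\label{eq:dim2}
\int(h^2+\kappa)\,d\mu\geq4\pi\Theta(y)+\limsup_{\eps\to0}\cR_\eps(1).
\end{equation}
This is essentially the argument of \cite{Schulze}. The second inequality in \eqref{eq:general} follows from $\Theta\geq1$, and is strict unless $\Theta=1$ almost everywhere.

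Assume now that the outer terms are equal, so that $\Theta=1$. We rescale the metric, and with it $\kappa$ and $h$, so that $\mu(X)=\sigma_m$. Let $\nu=\mu/\sigma_m$ and $W=h^2+\kappa$. Then $\int W\,d\nu=1$.

\smallskip
{\bf Claim 1:} For $\mu$-almost every $y$ we have $\cR_\eps(1)\to0$ as $\eps\to0$.

For $m=2$ this follows from \eqref{eq:dim2}. For $m\geq3$, a constant function is a minimiser for $\lambda=\mu$, and \eqref{eq:EL} reads $Q(1,f)=\int f\,d\mu$. So by \eqref{eq:bubble}
\begin{equation}\label{eq:const1}
\int\tau^{-k}d\mu=N\int\tau^{-k-2}d\mu+\cR(1).
\end{equation}
Combining this for $\tau=\tau_\eps$ with Lemmas \ref{lem:conc} and \ref{lem:harnack} and with \eqref{eq:const}, we find for almost every $y$
\begin{equation}\label{eq:defect}
\Big(\int P_y\,d\nu\Big)^k\Big(1+C_m^{-1}\limsup_{\eps\to0}\cR_\eps(1)\Big)\leq1 .
\end{equation}
Let $\tau$ be the function which Lemma \ref{lem:bary} associates to $\nu$. Then $\tau(y)\leq\int P_y\,d\nu\leq1$ almost everywhere. On the other hand, \eqref{eq:const1} and Chebyshev's inequality give
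$$\int\tau^{-k}d\nu\geq\int\tau\,d\nu\int\tau^{-k-2}d\nu\geq\int\tau^{-k-1}d\nu .$$
Hence $\tau=1$ and $\int P_y\,d\nu=1$ almost everywhere, and the claim follows from \eqref{eq:defect}.

\smallskip
Let $K_0\subset K$ be the set of points $y$ as in Claim 1. It has full measure and is dense in $K$. For $y\in K_0$, Fatou's lemma gives $n_y=hP_y$ almost everywhere. The functions $\tau_\eps^{-k-1}$ have a uniform positive lower bound on $K$, and $\cd_y$ is a positive linear functional. So $\cd_y(1)=0$, and therefore $\cd_y=0$. This means that
\begin{equation}\label{eq:eigen}
|\nabla P_y|^2=2P_y-WP_y^2,\qquad\int\langle\nabla f,\nabla P_y\rangle\,d\nu=m\int f\,(WP_y-1)\,d\nu
\end{equation}
for $y\in K_0$ and all Lipschitz functions $f$.

\smallskip
{\bf Claim 2:} For $y,z\in K_0$ we have, $\mu$-almost everywhere,
\begin{equation}\label{eq:polar}
P(y,z)=P_y+P_z-WP_yP_z-\langle\nabla P_y,\nabla P_z\rangle .
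\end{equation}

The inequality $\geq$ is Lemma \ref{lem:angle}, since $n_yn_z=h^2P_yP_z$. Taking $f=1$ in \eqref{eq:eigen} gives $\int WP_y\,d\nu=1$. Taking $f=P_z$ and exchanging $y$ and $z$ shows that $c=\int P_z\,d\nu$ does not depend on $z\in K_0$. It also shows that the $\nu$-integral of the right-hand side of \eqref{eq:polar} is
$$e(y,z):=(m+2)c-(m+1)\int WP_yP_z\,d\nu .$$
Thus $P(y,\cdot)-e(y,\cdot)$ is continuous on $K$ and non-negative on $K_0$. By Fubini's theorem its $\nu$-integral is $c-(m+2)c+(m+1)c=0$. So it vanishes identically, which proves the claim.

\smallskip
{\bf The sphere:} Choose a countable dense set $K_1\subset K_0$. Then choose a point $x$ with $W(x)\geq1$ at which \eqref{eq:polar} and the first equation in \eqref{eq:eigen} hold for all $y,z\in K_1$. With $\varrho=W(x)^{-1/2}\leq1$, define
$$\Pi(y)=\big(\nabla P_y(x),\ \varrho^{-1}P_y(x)-\varrho\big)\in T_x\Sigma\oplus\R\cong\R^{m+1}.$$
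These equations say that
$$|\Pi(y)|=\varrho,\qquad|\Pi(y)-\Pi(z)|^2=2P(y,z).$$
So $\Pi$ extends to an embedding of $K$ into the sphere of radius $\varrho$, with the same identities. It preserves $\ch^m$, because $2\md r/r^2\to1$ as $r\to0$. Hence
$$\sigma_m=\mu(X)\leq\ch^m(K)\leq\sigma_m\varrho^m .$$
It follows that $\varrho=1$, that $\mu=\ch^m\res K$, and that the compact set $\Pi(K)$ is the whole unit sphere.

As $\kappa\leq W(x)=1$, there is $R\leq D/2$ with $\sn R=1$. By \eqref{eq:cos}, two points of $\partial B_R$ in the unit directions $e,e'$ from the centre have distance $l$ with $2\md l=|e-e'|^2$. So $\Pi^{-1}$ gives an isometry $\iota$ from $\partial B_R$ onto $(K,\min\{d,D\})$. If $R<D/2$, all distances in $\partial B_R$ are less than $D$. If $R=D/2$, the image of a great circle arc shows that $d\leq D$ on $K$. In both cases $\iota$ is isometric for $d$.

\smallskip
{\bf The ball:} Let $R<D/2$, and let $o\in X$ be the midpoint of a pair of antipodal points of $K$. Comparison for the triangle formed by these two points and any $y\in K$ gives $d(o,y)\leq R$. Since $y$ has distance $2R$ from its antipode, $d(o,y)=R$. Extend $\iota$ by mapping each radius of $B_R$ to the corresponding geodesic from $o$. Comparison for the triangles with vertices $o,y,z$, where $y,z\in K$, shows that the extension is $1$-Lipschitz. Any two points of $B_R$ lie on a chord, and $\iota$ preserves the distance between its endpoints. So $\iota$ is isometric on $B_R$.
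\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:willmore}]
We check Definition \ref{def:mc} with $h=|\bfH|/m$. On $\{r_y<D\}$ the function $P_y$ is smooth, and its ambient Hessian is at least $1-\kappa P_y$. Let $f\geq0$ be a $C^1$ function with compact support in this set, and let $\bar\nabla$ be the ambient gradient. The mean curvature of an integral varifold is normal almost everywhere \cite[5.8]{Brakke}. So the first variation along $f\bar\nabla P_y$ gives
$$\int\big(mf(1-\kappa P_y)+\langle\nabla f,\nabla P_y\rangle\big)d\mu\leq-\int f\langle\bfH,\bar\nabla P_y\rangle\,d\mu\leq m\int fhn_y\,d\mu .$$
This extends to Lipschitz $f$, since the tangential gradients of a uniformly convergent sequence with bounded Lipschitz constants converge weakly on a rectifiable set. Now apply Lemma \ref{lem:cutoff} and Theorem \ref{thm:general}.
\end{proof}

\appendix
\section{}

\subsection{Lower semicontinuity}
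For $\omega=1$ the following is the usual lower semicontinuity of mass.

\begin{lemma}\label{lem:lsc}
If $T_j$ and $T$ are integral $m$-cycles in $X$ with $\Fill[T_j-T]\to0$, then $\bfM_\varphi[T]\leq\liminf\bfM_\varphi[T_j]$.
\end{lemma}
\begin{proof}
We may assume that $\bfM_\varphi[T_j]$ converges and that $T_j-T=\partial S_j$ with $\sum\bfM[S_j]<\infty$. Choose finitely many disjoint $\delta$-charts $E_i$ which carry all but $\delta$ of $\bfM_\varphi[T]$, with coordinate maps $\pi_i:E_i\to\R^m$. Extend each component of $\pi_i$ to a $(1+\delta)$-Lipschitz function on $X$. By Hadamard's inequality, the Jacobian of $\pi_i$ on any rectifiable set is at most $(1+\delta)^m$.

For small $s$ the sets $O_i=\{d(\cdot,E_i)<s\}$ are disjoint. By the slicing theorem \cite[Theorem 5.6]{AK}, for almost every $s$ the mass of $\partial(S_j\res O_i)-(\partial S_j)\res O_i$ tends to zero as $j\to\infty$. Every $(m+1)$-current in $\R^m$ vanishes, so $(\pi_i)_\#(T_j\res O_i)\to(\pi_i)_\#(T\res O_i)$ in mass, and hence in $\bfM_\varphi$. By the area formula and subadditivity,
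\begin{multline*}
(1+\delta)^m\lim_j\bfM_\varphi[T_j]\geq\sum_i\bfM_\varphi[(\pi_i)_\#(T\res O_i)]\\
\geq\sum_i\Big((1+\delta)^{-m}\bfM_\varphi[T\res E_i]-(1+\delta)^m\bfM_\varphi[T\res(O_i\setminus E_i)]\Big).
\end{multline*}
Let $s\to0$ and then $\delta\to0$.
\end{proof}

\subsection{Barycentres}
For $\kappa=0$ the next lemma is the variance inequality, see \cite{Sturm}.

\begin{lemma}\label{lem:bary}
Let $\alpha$ be a probability measure on $X$ with compact support, which is not a Dirac mass. There are $o\in X$, $A>0$ and $b\geq0$ such that $\tau=A+bP_o$ satisfies
$$\tau(y)\leq\int P_y\,d\alpha\quad\text{for all }y\in X,\qquad\int\tau\,d\alpha=\kappa A^2+2Ab=N .$$
\end{lemma}
\begin{proof}
Put $g(y)=\int P_y\,d\alpha>0$. If $A=g(o)$ and $b=1-\kappa A$, then both sides of the second assertion equal $2A-\kappa A^2$.

{\bf The case $\kappa\leq0$:} By triangle comparison, each function $P_x$, and hence $g$, satisfies $g''+\kappa g\geq1$ weakly along unit speed geodesics. So $g$ is uniformly convex, and has a minimum point $o$. Choose $A$ and $b$ as above. Along a geodesic starting at $o$, the function $\psi=g-A-b\md$ satisfies $\psi''+\kappa\psi\geq0$, $\psi(0)=0$ and $\psi'(0+)\geq0$. Hence $\psi\geq0$.

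{\bf The case $\kappa>0$:} We scale so that $\kappa=1$. The Euclidean cone over $X$, with
$$d\big((x,s),(y,t)\big)^2=s^2+t^2-2st\,(1-P(x,y)),$$
is a $\CAT(0)$ space \cite[II.3.14]{BH}. We regard $\alpha$ as a measure on $X\times\{1\}$. Its mean squared distance from $(y,t)$ is $\hat g(y,t)=1+t^2-2t(1-g(y))$. By the case $\kappa=0$, there is a point $(o,b)$ of the cone with
$$\hat g(y,t)\geq\hat g(o,b)+b^2+t^2-2bt\,(1-P_o(y))\qquad\text{for all }(y,t).$$
Letting $t\to\infty$ gives $g\geq1-b+bP_o$, so we put $A=1-b$. If $b>0$, then $b$ minimises $\hat g(o,\cdot)$, which gives $A=g(o)$. If $b=0$, then $\tau=N=1$.
\end{proof}

\subsection{The law of cosines along a rectifiable set}

\begin{lemma}\label{lem:angle}
Let $\mu$ be a rectifiable measure in $X$ and $y,z\in X$. Then, $\mu$-almost everywhere,
$$P(y,z)\geq P_y+P_z-\kappa P_yP_z-\langle\nabla P_y,\nabla P_z\rangle-n_yn_z .$$
\end{lemma}
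\begin{proof}
Let $x\neq y,z$ be a density point of a chart, at which the metric differential and the gradients of $r_y,r_z,P_y,P_z$ exist.

Suppose first that $\kappa>0$ and that the triangle $xyz$ has perimeter at least $2D$. If $r_y\geq D$, the right-hand side is $2/\kappa-P_z$, and the claim follows from $d(y,z)\geq D-r_z$. The case $r_z\geq D$ is symmetric. Otherwise $0<2D-r_y-r_z\leq\min\{d(y,z),D\}$, so that
$$P(y,z)\geq\md(2D-r_y-r_z)=P_y+P_z-\kappa P_yP_z+\sn r_y\sn r_z .$$
The claim then follows from the Cauchy--Schwarz inequality.

In the remaining cases the triangle has a comparison angle $\vartheta$ at $x$. Consider the points
$$p_y=\big(\nabla r_y,(1-|\nabla r_y|^2)^{1/2}\big),\qquad p_z=\big(\nabla r_z,(1-|\nabla r_z|^2)^{1/2}\big)$$
of the upper unit hemisphere in $T_x\Sigma\oplus\R$. By \eqref{eq:cos} we have to show that $\angle(p_y,p_z)\leq\vartheta$. We may assume that $\vartheta<\pi$, and fix $\vartheta'\in(\vartheta,\pi)$. The set
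$$\mathcal C=\{(\cos\phi,\cos\phi')\,:\,\phi,\phi'\in[0,\pi],\ |\phi-\phi'|\leq\vartheta'\}$$
is closed and symmetric about the origin. It is convex, because $\cos\phi\mapsto\cos((\phi-\vartheta')_+)$ is concave.

At all points near $x$, the angle between the geodesics to $y$ and $z$ is at most $\vartheta'$. Consider a short unit speed geodesic starting at $x$. By the first variation formula \cite[II.3.6]{BH} and the triangle inequality for angles, the pair of right derivatives of $(r_y,r_z)$ along it lies in $\mathcal C$. By convexity, so does the pair of difference quotients between its endpoints. Letting the endpoint tend to $x$ in the chart, we get $(dr_y(e),dr_z(e))\in\mathcal C$ for every unit vector $e\in T_x\Sigma$. This means that $|\angle(e,p_y)-\angle(e,p_z)|\leq\vartheta'$ for every $e$ on the equator. Prolong the arc from $p_y$ to $p_z$ until it meets the equator, and take $e$ to be that point. Then $\angle(p_y,p_z)\leq\vartheta'$, and we let $\vartheta'\to\vartheta$.
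\end{proof}

\end{document}
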